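\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cR{\mathcal{R}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title[Double roots modulo primes]{Double roots modulo primes and squarefree field discriminants of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study polynomials of large degree with independent, identically distributed, bounded integer coefficients. We show that with probability close to one such a polynomial has at most one double root and no triple root modulo every large prime simultaneously. It follows that the probability that the associated field discriminant is squarefree converges to an Euler product. For polynomials with coefficients $0$ and $1$ the limit exceeds $\frac12$. We also show that a double root modulo $p$ occurs with probability $\frac1{p+1}$, with an error term that is uniform in $p$. The main tool is a geometric sieve that applies even when each coefficient takes only two values.
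\end{abstract}

\maketitle

\section{Introduction}

Fix $\xi_0,\xi_n\in\{-1,1\}$, let $\xi_1,\dots,\xi_{n-1}$ be i.i.d.\ random integers whose law does not depend on $n$, and put
\[
P(z):=\sum_{j=0}^n\xi_jz^j .
\]
We assume throughout that
\begin{equation}\label{eq:assumption}
\xi_1\text{ is not almost surely constant, and }|\xi_1|\le M\text{ for some constant }M\ge1.
\end{equation}
Let $\sigma$ be the greatest common divisor of the differences between values of $\xi_1$. Modulo a prime dividing $\sigma$ the polynomial is not random, and we leave such primes aside.

Peled, Sen and Zeitouni \cite{PSZ} and Feldheim and Sen \cite{FS} proved, under a bound on the largest atom, that polynomials with bounded i.i.d.\ integer coefficients rarely have a nonzero complex double root. Thus $\disc P$ is typically a nonzero integer. Its prime factors are the primes modulo which $P$ has a double root, and these are the subject of this paper.

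If $\disc P\ne0$, then $\Q[z]/(P)$ is a product of number fields, and we write $\Delta(P)$ for the product of their discriminants. Otherwise we set $\Delta(P)=0$. For irreducible $P$ this is the discriminant of the field generated by a root. We prove the following.

\begin{theorem}\label{thm:main}
There are numbers $\lambda_p$, one for each prime and independent of the coefficient distribution, such that under \eqref{eq:assumption}
\[
\lim_{n\to\infty}\P\Big(p^2\nmid\Delta(P)\text{ for every prime }p\nmid\sigma\Big)=\prod_{p\nmid\sigma}\lambda_p .
\]
They satisfy $\lambda_2\ge\frac23$ and $\lambda_p\ge1-\frac{2}{(p+1)^2}$ for odd $p$. In particular, if $\sigma=1$, the probability that $\Delta(P)$ is squarefree converges to a constant larger than $\frac12$.
\end{theorem}

This rests on two results about double roots. By a double or triple root we mean a root of multiplicity at least two or three. Call a prime $p$ \emph{degenerate} for $P$ if $P$ has a triple root, or two distinct double roots, in $\overline{\F}_p$.

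\begin{theorem}\label{thm:all}
Under \eqref{eq:assumption}, uniformly for $y\ge1$,
\[
\P\Big(\text{some prime }p>y,\ p\nmid\sigma,\text{ is degenerate for }P\Big)=O\big(y^{-1}+n^{-1/4}\big).
\]
\end{theorem}

\begin{theorem}\label{thm:one}
Under \eqref{eq:assumption} there is a constant $C$ such that, uniformly over all primes $p\nmid\sigma$,
\[
\P\Big(P\text{ has a double root in }\overline{\F}_p\Big)=\frac1{p+1}+O\Big(\frac{1}{p\,n^{1/4}}+\frac{\log^Cn}{n^2}\Big).
\]
\end{theorem}

Several comments are in order.
\begin{enumerate}
\item Kogler \cite{Kog} recently showed that a monic $0,1$ polynomial with constant term $1$ is irreducible with probability tending to one. Hence, for large $n$, more than half of these polynomials define a number field of degree $n$ with squarefree discriminant. The normal closure of such a field is an $A_n$-extension of $\Q(\sqrt{\Delta})$ unramified at all finite primes \cite{Kondo}. For $\pm1$ coefficients and even $n$, the reduction $(z^{n+1}-1)/(z-1)$ modulo $2$ is squarefree, so $\Delta(P)$ is squarefree with limiting probability $\prod_{p>2}\lambda_p>\frac34$.

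\item The closest earlier work is by Blachar, Breuillard and Kozma \cite{BBK}. For laws whose R\'enyi entropy of order $2$ exceeds $12$, they prove that with high probability \emph{some} prime divides $\disc P$ exactly once. They predict that a double root modulo $p$ has probability about $1/p$, and they regard the exclusion of repeated factors of large degree as out of reach of the available methods. Theorem~\ref{thm:one} excludes these factors for every prime and every law.

\item The difficulty is one of counting. There are only $e^{O(n)}$ polynomials, whereas the discriminant may have prime factors of size $e^{cn\log n}$, and a repeated factor modulo $p$ may have degree of order $n$. So equidistribution, as used in \cite{BV,BSKK,HPX,BBK}, cannot reach all candidates. Poonen's Frobenius trick \cite{Poo04} handles large factors for a fixed prime, but it needs many exponents divisible by $p$ and gives nothing for $p>n$. See \cite{Baz} for squarefree polynomials with restricted coefficients over a finite field.

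\item For fixed degree and coefficients in a growing box, the density of squarefree discriminants was found by Bhargava, Shankar and Wang \cite{BSW}. In that model the analogue of Theorem~\ref{thm:all} comes from the geometric sieve of Ekedahl and Poonen \cite{Eke,Poo03}, which needs each coefficient to have a long range. Unlike \cite{BSW}, we treat only the field discriminant. We do not prove that $\disc P$ itself is squarefree with positive probability; see Section~\ref{sec:open}.

\item For very large $p$, Theorem~\ref{thm:one} is a statement about complex double roots. It then gives the bound $O(n^{-2})$ of \cite{FS} up to a power of $\log n$, with no condition on the atoms. The exponent $2$ is best possible by \cite{PSZ}.
\end{enumerate}

Our main tool is a general sieve. Let $\cR=\Z[x_1,\dots,x_k]$. For an integer $E\ge0$, let $\cR_E$ be the set of polynomials of degree at most $E$ whose coefficients have absolute values summing to at most $2^E$. For an ideal $\fa$, let $h_\fa(E)$ be the base $2$ logarithm of the number of classes modulo $\fa$ that meet $\cR_E$. The \emph{dimension} of a prime ideal $\fp$ is the Krull dimension of $\cR/\fp$. A random vector $X\in\cR^r$ is \emph{$Q$-spread at $\fp$} if
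\[
\P\big(F(X)\in\fp\big)\le 1/Q
\]
for every $F\in\cR[u_1,\dots,u_r]$ of degree at most $Q$ in $u$ whose coefficients do not all lie in $\fp$.

\begin{theorem}\label{thm:sieve}
Let $1\le m<r\le N$ be integers and let $Q\ge1$. Let $\fp_0$ be a prime of $\cR$ of dimension $m$ with $h_{\fp_0}(E)\le NE^m$ for all $E\ge1$. Let $\cG$ be a set of primes, each containing $\fp_0$, such that every prime $\fp$ with $\fp_0\subseteq\fp\subseteq\fq\in\cG$ belongs to $\cG$. Let $X_0,\dots,X_m$ be independent random vectors in $(\cR_N)^r$, each $Q$-spread at every member of $\cG$. Then
\[
\P\Big(X_0+\dots+X_m\equiv0 \bmod \fq\ \text{ for some }\fq\in\cG\Big)\le CN^CQ^{-c},
\]
where $C,c>0$ depend only on $k$ and $r$.
\end{theorem}

In words, $r$ random equations on a base of dimension less than $r$ have no common solution in $\cG$, however many points $\cG$ has. The proof uses auxiliary polynomials in place of a union bound. The idea of counting tangencies by passing a polynomial through the $1$-jets of a family of curves is due to Ellenberg, Solymosi and Zahl \cite{ESZ}. Their theorem concerns curves of bounded degree over one field, and limits the number of curves in terms of the characteristic. Here the degree grows and all characteristics have to be treated at once.

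The rest of this section reduces Theorems~\ref{thm:main}--\ref{thm:one} to four lemmata. Theorem~\ref{thm:sieve} is proved in Section~\ref{sec:sieve}, and the lemmata in Sections~\ref{sec:generic}--\ref{sec:unity}.

\subsection{Proof overview}

\noindent{\bf Preliminaries.} We always take $n$ large. Outside Section~\ref{sec:sieve}, the constants $c,C>0$ depend only on the law of $\xi_1$, and they may change from line to line. Write $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. We have $1-|\E e(\xi_1\theta)|^2\ge c\sum\|(a-b)\theta\|^2$, summed over values $a,b$ of $\xi_1$. Since $\sigma$ is an integer combination of the numbers $a-b$, this gives
\begin{equation}\label{eq:fourier}
|\E\, e(\xi_1\theta)|\le\exp\big(-c\|\sigma\theta\|^2\big).
\end{equation}
The \emph{order} of a nonzero field element is its multiplicative order. An element is \emph{$T$-generic} if it is nonzero, has order larger than $T$ (possibly infinite), and lies in no finite field with at most $2^T$ elements. Note that $P(0)$ is nonzero modulo every prime.

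\medskip
\noindent{\bf Main lemmata.} We treat three kinds of roots separately. Generic roots are handled by the sieve. In the first two lemmata, $s$ is an integer with $\log^2n\le s\le n^{1/20}$, and $T=s^{16}$.

\begin{lemma}[generic roots, one prime]\label{lem:one}
For every prime $p\nmid\sigma$ with $p\le e^{n^3}$, the probability that $P$ has a $T$-generic double root in $\overline{\F}_p$ is at most $e^{-cs}$.
\end{lemma}

\begin{lemma}[generic roots, all large primes]\label{lem:all}
With probability at least $1-e^{-cs}$ there is no prime $p>2^T$ such that $P$ has a $T$-generic triple root, or two distinct $T$-generic double roots, in $\overline{\F}_p$.
\end{lemma}

Roots in small fields produce the main terms. For these we use equidistribution. Below, $d_0$ is the absolute constant of Lemma~\ref{lem:gcd}.

\begin{lemma}[small rings]\label{lem:equi}
Let $d$ be an integer with $d_0\le d\le n^{1/12}$. Let $A$ be a quotient ring of $\Z[z]$ with fewer than $2^d$ elements, in which $z$ and $\sigma$ are units. Suppose that either
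\begin{enumerate}[(a)]
\item $A$ is annihilated by a positive integer not exceeding $n^{1/3}$, or
\item $z$ has order larger than $2d^2$ in every residue field of $A$.
\end{enumerate}
Then $\big|\P(P=w\text{ in }A)-|A|^{-1}\big|\le\exp(-cn^{1/4})$ for all $w\in A$.
\end{lemma}

There remain the roots of unity of small order in large characteristic. These are the source of the term $n^{-2}$ in Theorem~\ref{thm:one}.

\begin{lemma}[roots of unity of small order]\label{lem:unity}
Let $1\le T\le n^{1/4}$.
\begin{enumerate}[(a)]
\item If $p>n^{1/3}$ and $\alpha\in\overline{\F}_p$ has order at most $T$, then $\alpha$ is a double root of $P$ with probability at most $CT^2(p^{-1}n^{-1/3}+n^{-2})$.
\item The probability that, for some prime $p>n^{1/3}$, the polynomial $P$ has a double root in $\overline{\F}_p$ of order at most $T$, is at most $CT^2n^{-1/3}\log n$.
\end{enumerate}
\end{lemma}

\subsection{Deduction of the theorems}

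Set
\[
s_1=\lceil\log^2n\rceil,\quad T_1=s_1^{16},\quad s_2=T_1^2,\quad T_2=s_2^{16},\quad d=T_2^2,\quad T_3=2d^2 .
\]
All of these are $O(\log^Cn)$. Also put $B=n^{T_2}$ and $K=\lceil\log n\rceil$.

Let $p\nmid\sigma$. The letter $\pi$ denotes a monic irreducible polynomial in $\F_p[z]$ other than $z$, and $|\pi|=p^{\deg\pi}$. We call $\pi$ \emph{exceptional} if $p>n^{1/3}$ and its roots have order at most $T_3$. Otherwise we call it \emph{small} if $|\pi|\le B$ and \emph{large} if $|\pi|>B$. For each $p$, the exceptional $\pi$ have at most $T_3^2$ roots in total, and there are at most $2B$ small $\pi$.

The roots of a large $\pi$ are $T_2$-generic. Indeed, if $p\le n^{1/3}$, a root of order at most $T_2$ would force $|\pi|\le p^{T_2}\le B$, and the other conditions are immediate. So Lemma~\ref{lem:one} gives, for $p\le e^{n^3}$,
\begin{equation}\label{eq:large}
\P\big(\pi^2\mid P\bmod p\text{ for some large }\pi\big)\le e^{-cs_2}.
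\end{equation}
If $f$ is a product of at most $2K$ small polynomials, repetitions allowed, then $p^{\deg f}\le B^{2K}<2^d$. Lemma~\ref{lem:equi} applies to $\F_p[z]/(f)$ and gives
\begin{equation}\label{eq:small}
\P(f\mid P\bmod p)=p^{-\deg f}+O\big(\exp(-cn^{1/4})\big).
\end{equation}
This error stays smaller than every power of $1/n$ when multiplied by $\exp(\log^Cn)$. We also use
\begin{equation}\label{eq:euler}
\prod_\pi\big(1-|\pi|^{-2}\big)=\frac{1-p^{-1}}{1-p^{-2}}=\frac p{p+1},\qquad\sum_{|\pi|>y}|\pi|^{-2}\le\frac2y,\qquad\sum_\pi|\pi|^{-2}\le1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
The complex roots of $P$ have modulus at most $M+1$, so $|\disc P|<\frac12e^{n^3}$. For all primes $p>\frac12e^{n^3}$ the event in question is therefore the same, and we may assume that $p\le e^{n^3}$.

Let $W$ be the number of small $\pi$ with $\pi^2\mid P\bmod p$. By \eqref{eq:small}, for $j\le K$ the moment $\E\binom Wj$ equals the $j$-th elementary symmetric function of the numbers $|\pi|^{-2}$, $\pi$ small, up to an error $O(n^{-3})$. That symmetric function is at most $1/j!$, and $1/K!=O(n^{-3})$. The Bonferroni inequalities give
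\[
\P(W=0)=\prod_{\pi\text{ small}}\big(1-|\pi|^{-2}\big)+O(n^{-2}).
\]
Inserting the large and the exceptional $\pi$ changes the product by $O(B^{-1}+T_3^2p^{-1}n^{-1/3})$. Hence $\P(W>0)=\frac1{p+1}+O(p^{-1}n^{-1/4}+n^{-2})$. Large double factors are negligible by \eqref{eq:large}. By Lemma~\ref{lem:unity}(a), exceptional ones contribute $O\big(T_3^4(p^{-1}n^{-1/3}+n^{-2})\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Lemma~\ref{lem:unity}(b), outside an event of probability $O(n^{-1/4})$ no prime has an exceptional double factor. Then every double root modulo a prime $p>2^{T_1}$ is $T_1$-generic. So Lemma~\ref{lem:all}, with $s=s_1$, disposes of all these primes.

By \eqref{eq:large}, the probability that some $p\le2^{T_1}$ has a large double factor is at most $2^{T_1}e^{-cT_1^2}$. If all double factors modulo $p$ are small and $p$ is degenerate, then $P\bmod p$ is divisible by $\pi^2$ with $\deg\pi\ge2$, or by $\pi^3$ with $\pi$ linear, or by $\pi_1^2\pi_2^2$ with $\pi_1\neq\pi_2$ linear, these polynomials being small. By \eqref{eq:small} this has probability at most $4p^{-2}+O(B^2\exp(-cn^{1/4}))$. Now sum over $y<p\le2^{T_1}$.
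\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a maximal ideal $\fm=(p,\pi)$ of $\Z[z]$, let $\cO_\fm$ be the $\fm$-adic completion. It is a power series ring $\cO[[t]]$, where $\cO$ is the ring of integers of the unramified extension of $\Q_p$ of degree $\deg\pi$. If $f\in\cO_\fm$ and $\cO_\fm[1/p]/(f)$ is a finite product of finite extensions of $\Q_p$, let $\delta_\fm(f)$ be the $p$-adic valuation of the product of their discriminants. Otherwise put $\delta_\fm(f)=\infty$. When $\disc P\neq0$, which by Theorem~\ref{thm:one} has probability $1-o(1)$, Hensel's lemma gives
\[
v_p(\Delta(P))=\sum_\pi\delta_{(p,\pi)}(P).
\]
Here $\delta_\fm(f)=0$ if $\pi$ divides $f\bmod p$ at most once. If $p$ is odd, $\pi$ is linear and divides $f\bmod p$ exactly twice, then the algebra is quadratic over $\Q_p$, so $\delta_\fm(f)\le1$ whenever it is finite. In particular, if $\disc P\ne0$ and the odd prime $p$ is not degenerate, then $p^2\nmid\Delta(P)$.

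Let $f_\fm\in\cO_\fm$ be independent and Haar distributed. Almost surely $f_\fm\not\equiv0\bmod p$. Almost surely, too, its Weierstrass polynomial is separable: the derivative of $f_\fm$ has finitely many zeros in the open unit disc, and each of them rules out at most one value of the constant term. By Krasner's lemma, $\delta_\fm$ is therefore finite and locally constant almost everywhere. Define
\[
\lambda_p:=\P\Big(\sum_\pi\delta_{(p,\pi)}(f_{(p,\pi)})\le1\Big).
\]
The multiplicity of $\pi$ in $f_\fm\bmod p$ is at least $j$ with probability $|\pi|^{-j}$. So \eqref{eq:euler} gives $\lambda_2\ge\frac23$, and for odd $p$
\[
\lambda_p\ge\frac p{p+1}\Big(1+(p-1)\frac{p^{-2}-p^{-3}}{1-p^{-2}}\Big)=1-\frac2{(p+1)^2}.
\]
The product of these bounds over $3\le p\le31$ exceeds $0.766$, and $\sum_{p\ge37}2(p+1)^{-2}<0.02$. Hence $\prod_{p>2}\lambda_p>\frac34$ and $\prod_p\lambda_p>\frac12$.

Fix $y\ge2$ and $y'$. By Lemma~\ref{lem:equi}(a), the image of $P$ in the product of the $\cO_\fm$ over $p\le y$, $p\nmid\sigma$, $|\pi|\le y'$ converges in law to Haar measure. By \eqref{eq:large}--\eqref{eq:euler}, the probability that $\pi^2\mid P\bmod p$ for some such $p$ and some $|\pi|>y'$ is at most $2y/y'+o(1)$. The same bound holds in the Haar model. Letting $n\to\infty$ and then $y'\to\infty$, we get
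\[
\P\big(p^2\nmid\Delta(P)\text{ for all }p\le y,\ p\nmid\sigma\big)\longrightarrow\prod_{p\le y,\ p\nmid\sigma}\lambda_p .
\]
By Theorem~\ref{thm:all}, the primes $p>y$ change the probability by $O(1/y)+o(1)$. Finally let $y\to\infty$.
\end{proof}

\section{The geometric sieve}\label{sec:sieve}

Here we prove Theorem~\ref{thm:sieve}. In this section constants depend only on $k$ and $r$.

We have $\cR_E\cdot\cR_{E'}\subseteq\cR_{E+E'}$, and a sum of at most $2^\ell$ elements of $\cR_E$ lies in $\cR_{E+\ell}$. A polynomial $F(u_1,\dots,u_r)$ of degree at most $D\ge1$ has at most $\binom{D+r}r\le2^{2DN}$ terms. So if its coefficients lie in $\cR_E$, then
\begin{equation}\label{eq:size}
F(y)\in\cR_{E+4DN}\qquad\text{for all }y\in(\cR_{2N})^r .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:sieve}}

We use two claims, which are proved in Section~\ref{sec:claims}. Say that a prime $\fp$ of dimension $d$ has \emph{weight at most $a$} if $h_\fp(E)\le aE^d$ for all sufficiently large $E$. The first claim is a crude arithmetic B\'ezout inequality.

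\begin{claim}\label{cl:bezout}
Let $\fp$ have dimension $d\ge1$ and weight at most $a$, and let $H\in\cR_{E_0}\setminus\fp$, where $E_0\ge1$. Then $\fp+(H)$ has at most $CaE_0$ minimal primes. Each has dimension $d-1$ and weight at most $CaE_0$.
\end{claim}

The second is a form of Siegel's lemma.

\begin{claim}\label{cl:siegel}
Let $\fp\supseteq\fp_0$ be prime, let $D\ge1$ be an integer, and put $J=\lfloor\frac12\binom{D+r}r\rfloor$. There is an integer $E$ with $4DN\le E\le CDN\log(2DN)$ such that the following holds. For any $J-1$ vectors in $(\cR_N)^r$ there is $F\in\cR[u_1,\dots,u_r]$ of degree at most $D$, with coefficients in $\cR_{E+1}$ and not all in $\fp$, whose values at these vectors lie in $\fp$.
\end{claim}

For $\fp\in\cG$ of dimension $d$, define
\[
\beta(\fp):=\max_w\ \P\Big(w+X_0+\dots+X_d\equiv0\bmod\fq\ \text{ for some }\fq\in\cG,\ \fq\supseteq\fp\Big),
\]
where $w$ runs over the possible values of $X_{d+1}+\dots+X_m$. We show by induction on $d$ that there are $C_d\ge1$ and $0<c_d\le1$ such that
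\begin{equation}\label{eq:induction}
\beta(\fp)\le C_d(aN)^{C_d}Q^{-c_d}\qquad\text{whenever $\fp$ has weight at most $a$, }a\ge1.
\end{equation}
The theorem is the case $\fp=\fp_0$, $a=N$. (If $\fp_0\notin\cG$, then $\cG$ is empty.)

If $d=0$, then $\fp$ is maximal. Applying the spread hypothesis to $F=u_1+w_1$ gives $\beta(\fp)\le1/Q$.

Now let $d\ge1$. Fix a maximizing $w$ and an integer $1\le D\le Q$, and take $J,E$ from Claim~\ref{cl:siegel}. Put $Y=w+X_0+\dots+X_{d-1}$, which lies in $(\cR_{2N})^r$. Let $S_1,\dots,S_J$ be independent copies of $X_d$, independent of $Y$. Call an index $i$ \emph{active} if
\[
Y+S_i\equiv0\bmod\fq_i\qquad\text{for some }\fq_i\in\cG\text{ containing }\fp,
\]
and in that case choose one such $\fq_i$. Each index is active with probability $\beta(\fp)$.

Let $F_i$ be the polynomial that Claim~\ref{cl:siegel} provides for the vectors $(S_j)_{j\ne i}$, chosen as a function of these vectors alone. Put
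\[
H_i:=F_i(S_i),\qquad G_i:=F_i(-Y).
\]
By \eqref{eq:size}, both lie in $\cR_{2E+1}$. We split the active indices into three classes.

\smallskip
\emph{Indices with $H_i\notin\fq_i$.} Let $I$ be the set of these. For $j\in I$ we have $-Y\equiv S_j\bmod\fq_j$, and so $G_i\equiv F_i(S_j)\bmod\fq_j$. Thus, for $i,j\in I$,
\[
G_i\in\fq_j\quad\text{if and only if}\quad i\ne j .
\]
It follows that the $2^{|I|}$ subset sums of $(G_i)_{i\in I}$ are distinct modulo $\fp_0$. They lie in $\cR_{3E}$, because $J\le2^{E-1}$. Therefore $|I|\le N(3E)^m$. Since $J\ge cD^r\ge cD^{m+1}$, we have, for every outcome,
\[
|I|/J\le CN^{m+1}D^{-1}\log^m(2DN)\le CN^{m+2}D^{-1/2}.
\]

\smallskip
\emph{Indices with $H_i\in\fp$.} The polynomial $F_i$ is independent of $S_i$, and $S_i$ is $Q$-spread at $\fp$. So a given index is in this class with probability at most $1/Q$.

\smallskip
\emph{Indices with $H_i\in\fq_i\setminus\fp$.} Condition on $S_1,\dots,S_J$. This determines $H_i$ and leaves the law of $Y$ unchanged. The prime $\fq_i$ contains a minimal prime $\fp'$ of $\fp+(H_i)$, and $\fp'\in\cG$ by the assumption on $\cG$. By Claim~\ref{cl:bezout} there are at most $\Lambda:=Ca(DN)^2$ such $\fp'$, each of dimension $d-1$ and weight at most $\Lambda$. Moreover $Y+S_i=(w+S_i)+X_0+\dots+X_{d-1}$, and $w+S_i$ is a possible value of $X_d+\dots+X_m$. So a given index is in this class with probability at most
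\[
\sum_{\fp'\in\cG}\beta(\fp')\le\Lambda\cdot C_{d-1}(\Lambda N)^{C_{d-1}}Q^{-c_{d-1}},
\]
the sum being over these minimal primes.

\smallskip
The expected proportion of active indices is $\beta(\fp)$. Adding the three estimates, we find
\[
\beta(\fp)\le CN^{m+2}D^{-1/2}+Q^{-1}+C_{d-1}\big(CaD^2N^3\big)^{C_{d-1}+1}Q^{-c_{d-1}} .
\]
The choice $D=\lfloor Q^{c_{d-1}/(4C_{d-1}+4)}\rfloor$ gives \eqref{eq:induction}. \qed

\subsection{Proofs of the claims}\label{sec:claims}

\begin{proof}[Proof of Claim~\ref{cl:bezout}]
Write $\fa=\fp+(H)$, and let $\fp_1,\dots,\fp_\ell$ be its minimal primes. The ring $\cR$ is catenary and all its maximal ideals have height $k+1$. So, by Krull's principal ideal theorem, each $\fp_i$ has dimension $d-1$.

Let $f$ and $g$ run over elements of $\cR_E$ representing its classes modulo $\fa$ and modulo $\fp$, respectively. The elements $f+Hg$ are distinct modulo $\fp$. Indeed, reduction modulo $\fa$ determines $f$, and then $g$ is determined because $H\notin\fp$. Hence
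\[
h_\fa(E)\le h_\fp(E+E_0+1)-h_\fp(E).
\]
Sum this inequality at $E,E+(E_0+1),E+2(E_0+1),\dots$ and use that $h_\fa$ is nondecreasing. We get $\lfloor E/(E_0+1)\rfloor\,h_\fa(E)\le h_\fp(2E)$, so that $h_\fa(E)\le CaE_0E^{d-1}$ for large $E$.

Choose $g_i\notin\fp_i$ lying in all $\fp_j$ with $j\ne i$. If $f_1,\dots,f_\ell\in\cR_E$ and $E$ is large, then $\sum_ig_if_i\in\cR_{2E}$. The class of this sum modulo $\fa$ determines each $f_i$ modulo $\fp_i$. Thus, for large $E$,
\[
\sum_{i=1}^\ell h_{\fp_i}(E)\le h_\fa(2E)\le CaE_0E^{d-1}.
\]
This bounds the weights. To bound $\ell$, it suffices to show that $h_{\fp_i}(E)\ge cE^{d-1}$ for large $E$. If $\cR/\fp_i$ has characteristic $p$, then $d-1$ of the variables are algebraically independent over $\F_p$. We count the polynomials in these variables of degree at most $E$ with coefficients $0$ or $1$. If it has characteristic $0$, then $d-2$ of the variables are algebraically independent over $\Q$. We count the polynomials in these of degree at most $E$ with coefficients in $[0,2^{E/2}]$. In both cases the polynomials lie in $\cR_E$ for large $E$, are distinct modulo $\fp_i$, and number at least $2^{cE^{d-1}}$.
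\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:siegel}]
Put $E_1=4DN$. Since $1\le h_\fp(\ell E_1)\le N(\ell E_1)^m$ for all $\ell\ge1$, this sequence cannot double at each of its first $C\log(2DN)$ steps. So there is $E=\ell E_1$ in the stated range with $h_\fp(E+E_1)\le2h_\fp(E)$.

Let $\nu=\binom{D+r}r$. Consider the $2^{\nu h_\fp(E)}$ polynomials of degree at most $D$ whose coefficients come from a fixed subset of $\cR_E$ representing its classes modulo $\fp$. By \eqref{eq:size}, their values modulo $\fp$ at the $J-1$ given vectors form at most $2^{2(J-1)h_\fp(E)}$ different tuples. As $2(J-1)<\nu$, two of the polynomials give the same tuple. Let $F$ be their difference.
\end{proof}

\section{Generic roots}\label{sec:generic}

This section proves Lemmata~\ref{lem:one} and~\ref{lem:all}. The task is to verify the spread hypothesis of Theorem~\ref{thm:sieve}. We first obtain a linear anti-concentration bound and then pass to hypersurfaces.

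\subsection{Linear recurrences}

The use of two short relations together with a lower bound for the Mahler measure goes back to Konyagin \cite{Kon}; see also \cite{BV,BBK}. We need Dobrowolski's theorem \cite{Dob} in the following form. If $d\ge3$ and $g\ne z$ is a monic, irreducible, non-cyclotomic integer polynomial of degree at most $d$, then its Mahler measure $\prod_{g(\gamma)=0}\max(1,|\gamma|)$ is at least $\exp(c_0/\log^3d)$, where $c_0>0$ is absolute.

\begin{lemma}\label{lem:gcd}
There is $d_0\ge3$ such that the following holds for $d\ge d_0$. Let $f,f_2$ be nonzero polynomials of degree less than $d$ with coefficients in $\{-1,0,1\}$. Put $\tilde f(z)=f_2(z^{d^2})$, and let $g$ be the monic greatest common divisor of $f$ and $\tilde f$. Then $g$ is a product of a power of $z$ and cyclotomic polynomials $\Phi_t$ with $t\le2d^2$, and
\[
0<|\Res(f/g,\tilde f/g)|\le4^{d^4}.
\]
\end{lemma}

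\begin{proof}
The complex roots of $f$ and $f_2$ have modulus less than $2$. A monic irreducible factor of $g$ has integer coefficients, degree less than $d$, and roots of modulus less than $2^{1/d^2}$. Its Mahler measure is therefore less than $2^{1/d}$. For large $d$ it must be $z$ or some $\Phi_t$, and $\sqrt{t/2}\le\varphi(t)<d$. The resultant is, up to sign, a product of fewer than $d^4$ nonzero differences of roots, each of modulus less than $4$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $s$ be a sufficiently large integer, and let $\Bbbk$ be an algebraically closed field whose characteristic is $0$ or a prime not dividing $\sigma$. Let $(c_j)_{j\ge0}$ be a nonzero sequence in $\Bbbk$ satisfying a linear recurrence of order at most $s$, all of whose characteristic roots are $s^{16}$-generic. Then for every set $I\subseteq\{1,\dots,n-1\}$ of $s^{10}$ consecutive integers,
\[
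\max_{w\in \Bbbk}\P\Big(\sum_{j\in I}\xi_jc_j=w\Big)\le e^{-cs}.
\]
\end{lemma}

\begin{proof}
Call a subfamily of $(c_j)_{j\in I}$ \emph{dissociated} if its subset sums are distinct. Suppose first that there is one of size $s$. Let $\mu$ be the smallest atom of $\xi_1$, and let $a,b$ be values of $\xi_1$ that are distinct in $\Bbbk$. The law of $\xi_j$ is a mixture in which the uniform law on $\{a,b\}$ has weight $2\mu$. Condition on the set of indices in the subfamily that use this component, and on all the other variables. If that set has size $\ell$, the conditional probability is at most $2^{-\ell}$. Averaging gives the bound $(1-\mu)^s$.

It remains to show that such a subfamily exists. Suppose not, and take a maximal dissociated subfamily. It has fewer than $s$ members, and every $c_j$ with $j\in I$ is a combination of them with coefficients in $\{-1,0,1\}$. Put $d=s^3$ and $j_0=\min I$. For $\ell\in\{1,d^2\}$ consider the vectors
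\[
\Big(\sum_{j<d}\epsilon_jc_{j_0+i+\ell j}\Big)_{0\le i<s},\qquad\epsilon\in\{0,1\}^d .
\]
All the indices lie in $I$, so there are at most $(2d+1)^{s^2}<2^d$ different vectors. Subtracting two choices of $\epsilon$ with the same vector, we obtain $f$ (for $\ell=1$) and $\tilde f$ (for $\ell=d^2$) as in Lemma~\ref{lem:gcd}. Applied to the shift operator, each of them maps $(c_{j_0+i})_{i\ge0}$ to a sequence whose first $s$ terms vanish. That sequence satisfies the same recurrence, so it is zero.

The sequence $(c_{j_0+i})_{i\ge0}$ is nonzero, since the characteristic roots are nonzero. Its minimal polynomial divides $f$ and $\tilde f$. Hence some characteristic root $\alpha$ satisfies $f(\alpha)=\tilde f(\alpha)=0$. As $\alpha$ is $s^{16}$-generic, Lemma~\ref{lem:gcd} shows that $g(\alpha)\ne0$. So $\Res(f/g,\tilde f/g)$ vanishes in $\Bbbk$, and $\Bbbk$ has characteristic $p\le4^{d^4}$. But then $|\F_p(\alpha)|\le p^d\le2^{s^{16}}$, a contradiction.
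\end{proof}

\subsection{Hypersurfaces}

A polynomial $L(u_1,\dots,u_r)$ is \emph{additive} if $L(u+u')=L(u)+L(u')$. In characteristic $0$ this means that $L$ is a linear form. In characteristic $p$ it means that $L$ is a linear combination of the monomials $u_i^{p^e}$. The next lemma uses a decoupling argument of the kind employed by Costello, Tao and Vu \cite{CTV}; see \cite{GK} for Littlewood--Offord bounds on varieties in characteristic $0$.

\begin{lemma}\label{lem:hyper}
Let $\Bbbk$ be algebraically closed, let $D\ge1$ and $\eta\le1$, and let $Y_0,\dots,Y_{r-1}$ be independent, finitely supported random vectors in $\Bbbk^r$. Suppose that $\P(L(Y_i)=w)\le\eta$ for all $i$, all $w\in \Bbbk$ and all nonzero additive $L$ of degree at most $D$. Then every nonzero $F\in \Bbbk[u_1,\dots,u_r]$ of degree at most $D$ satisfies
\[
\P\big(F(Y_0+\dots+Y_{r-1})=0\big)\le2D^{2r}\eta^{2^{-r}}.
\]
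\end{lemma}

\begin{proof}
Call a subset of $\Bbbk^r$ \emph{thin} if a nonzero polynomial of degree at most $D$ vanishes on it. We first show that a thin subgroup $\Gamma$ lies in the kernel of a nonzero additive polynomial of degree at most $D$. Let $L\ne0$ have least degree among the polynomials vanishing on $\Gamma$. For $t\in\Gamma$, the polynomial $L(u+t)-L(u)$ has smaller degree and vanishes on $\Gamma$, so it is zero. Then for each $u\in \Bbbk^r$, the polynomial $t\mapsto L(u+t)-L(u)-L(t)$ has smaller degree and vanishes on $\Gamma$. It too is zero, so $L$ is additive.

Let $\gamma_d(\delta)$ be the supremum of $\P(Y_0+\dots+Y_d\in V)$ over thin irreducible varieties $V$ of dimension at most $d$ and degree at most $\delta$. Taking $L=u_1$ shows that $\gamma_0(\delta)\le\eta$. For $d\ge1$, take such a $V$ and let $Y_d'$ be an independent copy of $Y_d$. By the Cauchy--Schwarz inequality,
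\[
\P(Y_0+\dots+Y_d\in V)^2\le\P\Big(Y_0+\dots+Y_{d-1}\in(V-Y_d)\cap(V-Y_d')\Big).
\]
The group $\Gamma=\{t:V+t=V\}$ is thin, because a translate of it lies in $V$. So $\P(Y_d'-Y_d\in\Gamma)\le\eta$. If $Y_d'-Y_d\notin\Gamma$, then by B\'ezout's inequality the intersection has at most $\delta^2$ components. Each is thin, of dimension less than $d$ and of degree at most $\delta^2$. Therefore
\[
\gamma_d(\delta)^2\le\eta+\delta^2\gamma_{d-1}(\delta^2),
\]
and by induction $\gamma_d(\delta)\le2\delta^{2d}\eta^{2^{-d}}$. Apply this with $d=r-1$ to each of the at most $D$ components of $\{F=0\}$.
\end{proof}

\subsection{Proofs of Lemmata~\ref{lem:one} and~\ref{lem:all}}

We apply Theorem~\ref{thm:sieve} to the vector $\sum_{j=0}^n\xi_jv_j$, with $N=n^4$, in three settings. The first gives Lemma~\ref{lem:one}, and the other two give Lemma~\ref{lem:all}.
\[
\begin{array}{c|c|c|c|c|c}
 &\cR&\fp_0&m&r&v_j\\ \hline
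\text{(i)}&\Z[x]&(p)&1&2&(x^j,\ jx^j)\\
\text{(ii)}&\Z[x]&(0)&2&3&(x^j,\ jx^j,\ j^2x^j)\\
\text{(iii)}&\Z[x,y]&(0)&3&4&(x^j,\ jx^j,\ y^j,\ jy^j)
\end{array}
\]
The bound on $h_{\fp_0}$ holds, since $h_{(p)}(E)\le(E+1)\log_2p$ in (i), and $h_{(0)}(E)\le(E+1)^{m-1}(E+2)$ in (ii) and (iii).

Let $\cG$ consist of the primes $\fq\supseteq\fp_0$ for which the images of the variables in the fraction field of $\cR/\fq$ are $T$-generic. In (ii) and (iii) we also require this field to have characteristic $0$ or larger than $2^T$, and in (iii) we require the two images to be distinct. The failure of any of these conditions passes from a prime to every prime containing it, so $\cG$ is as required in Theorem~\ref{thm:sieve}. If $P$ has roots of the kind described in one of the two lemmata, then the kernel $\fq$ of evaluation at these roots lies in the corresponding $\cG$, and $\sum\xi_jv_j\equiv0\bmod\fq$.

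Choose $(m+1)r\le16$ disjoint sets of $s^{10}$ consecutive indices in $\{1,\dots,n-1\}$. Group them into $m+1$ families of $r$ sets, and let $X_i$ be the sum of $\xi_jv_j$ over the $i$-th family. Add all the remaining terms to $X_0$. The $X_i$ are independent and lie in $(\cR_N)^r$. We claim that they are $Q$-spread at each $\fp\in\cG$, where $Q=e^{c's}$ and $c'>0$ is a small constant.

Let $\Bbbk$ be the algebraic closure of the fraction field of $\cR/\fp$, and let $\alpha,\beta\in \Bbbk$ be the images of $x,y$. Let $L$ be a nonzero additive polynomial over $\Bbbk$ of degree at most $Q$. Then $L(\sum\xi_jv_j)=\sum\xi_jc_j$, where $c_j=L(v_j)$.

In (ii) and (iii) the characteristic is $0$ or exceeds $2^T>Q$, so $L$ is linear. Then $c_j$ has the form
\[
(a_0+a_1j+a_2j^2)\alpha^j\qquad\text{or}\qquad(a_0+a_1j)\alpha^j+(b_0+b_1j)\beta^j .
\]
In (i) we have $j^p=j$ in $\F_p$, so
\[
c_j=\sum_{e:\ p^e\le Q}(a_e+b_ej)\big(\alpha^{p^e}\big)^j .
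\]
Here the elements $\alpha^{p^e}$ are $T$-generic. They are distinct, since otherwise $\alpha$ would lie in a field with at most $Q$ elements.

In all three cases the coefficients are not all zero. Hence $(c_j)$ is a nonzero sequence satisfying a recurrence of order at most $s$ with $T$-generic characteristic roots. By Lemma~\ref{lem:linear}, the hypothesis of Lemma~\ref{lem:hyper} holds for the sums over our sets, with $D=Q$ and $\eta=e^{-cs}$. For small $c'$ we have $2Q^{2r}\eta^{2^{-r}}\le1/Q$. This proves the claim; for $X_0$ we first condition on the additional terms, which merely translates $F$.

Theorem~\ref{thm:sieve} now bounds each of the three probabilities by $Cn^CQ^{-c}$. Since $s\ge\log^2n$, their sum is at most $e^{-cs}$ for a smaller constant $c$. \qed

\section{Roots in small fields}\label{sec:equi}

In this section we prove Lemma~\ref{lem:equi}, by a simple version of Konyagin's argument \cite{Kon}. Let $\chi$ be a nontrivial additive character of $A$. Define $\theta_j\in(-\frac12,\frac12]$ by $\chi(\sigma z^j)=e(\theta_j)$. By \eqref{eq:fourier},
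\[
|\E\chi(P)|\le\exp\Big(-c\sum_{j=1}^{n-1}\theta_j^2\Big).
\]
By Fourier inversion, it is enough to show that $\sum_{j=1}^{n-1}\theta_j^2\ge\frac12n^{1/4}$.

Since $|A|<2^d$, the pigeonhole principle gives polynomials $f$ and $\tilde f$ as in Lemma~\ref{lem:gcd} that vanish in $A$. The leading coefficient of $f$ is $\pm1$. Hence, for every unit $w$, the elements $w,wz,\dots,wz^{d-1}$ generate $A$ as a group.

In case (a), among any $d$ consecutive $\theta_j$ one is therefore nonzero, and it has absolute value at least $n^{-1/3}$. The sum is at least $\lfloor(n-1)/d\rfloor n^{-2/3}\ge\frac12n^{1/4}$.

In case (b), we claim that among any $2d^3$ consecutive $\theta_j$ one has absolute value at least $1/d$. This suffices, as $\lfloor(n-1)/(2d^3)\rfloor d^{-2}\ge n^{1/4}$. Suppose that $|\theta_j|<1/d$ for $j_0\le j<j_0+2d^3$. For $F=\sum F_jz^j\in\Q[z]$ of degree less than $2d^3$, put $\Theta(F)=\sum F_j\theta_{j_0+j}$. If $F\in\Z[z]$, then
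\[
e(\Theta(F))=\chi(\sigma z^{j_0}F).
\]
If $F$ is $z^if$ or $z^i\tilde f$, then $\Theta(F)$ is an integer of absolute value less than $1$, and so it is zero. The greatest common divisor $g$ can be written as $uf+v\tilde f$ with $u,v\in\Q[z]$ and both terms of degree less than $d^3+d$. By linearity, $\Theta(z^ig)=0$ for $0\le i<d$. By Lemma~\ref{lem:gcd} and assumption (b), $g$ is a unit in $A$. So $\chi$ is trivial on the generators $\sigma z^{j_0}g\cdot z^i$, $0\le i<d$, which is a contradiction. \qed

\section{Roots of unity of small order}\label{sec:unity}

This section proves Lemma~\ref{lem:unity}. Both parts rest on the following local estimate.

\begin{lemma}\label{lem:local}
Let $2\le N<n$, $U=\sum_{i=1}^N\xi_i$ and $V=\sum_{i=1}^Ni\xi_i$. If $m_1,m_2\ge1$ are coprime to $\sigma$, then for all integers $u,v$,
\[
\P\big(U\equiv u\bmod m_1,\ V\equiv v\bmod m_2\big)\le C\big(m_1^{-1}+N^{-1/2}\big)\big(m_2^{-1}+N^{-3/2}\big).
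\]
\end{lemma}

\begin{proof}
For real $\theta,\phi$ put $\Sigma(\theta,\phi)=\sum_{i=1}^N\|\theta+i\phi\|^2$. There is an integer $1\le h\le N/2$ with $\|h\phi\|\ge\frac14\min(1,N\|\phi\|)$. Since $\|h\phi\|\le\|\theta+i\phi\|+\|\theta+(i+h)\phi\|$, we get $\Sigma\ge c\min(N,N^3\|\phi\|^2)$. Also $\|\theta\|\le\|\theta+i\phi\|+N\|\phi\|$, so $N\|\theta\|^2\le2\Sigma+2N^3\|\phi\|^2$. Together these give
\[
\Sigma(\theta,\phi)\ge c\min\big(N,\ N\|\theta\|^2+N^3\|\phi\|^2\big).
\]
Multiplication by $\sigma$ permutes the residues modulo $m_1$ and modulo $m_2$. So by Fourier inversion and \eqref{eq:fourier}, the probability is at most
\[
e^{-cN}+\frac1{m_1m_2}\sum_{a\bmod m_1}\ \sum_{b\bmod m_2}\exp\Big(-cN\big\|\tfrac a{m_1}\big\|^2-cN^3\big\|\tfrac b{m_2}\big\|^2\Big).
\]
Comparing the sums with Gaussian integrals completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unity}]
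Fix an order $t\le T$ and put $N=\lfloor(n-1)/t\rfloor$. Let $U=\sum_{i=1}^N\xi_{ti}$ and $V=\sum_{i=1}^Ni\xi_{ti}$, and condition on all the other coefficients. If $\zeta$ is a primitive complex $t$-th root of unity, then
\[
P(\zeta)=\kappa+U,\qquad\zeta P'(\zeta)=\kappa'+tV,
\]
where $\kappa,\kappa'\in\Z[\zeta]$ are now fixed. An element $\alpha\in\overline{\F}_p$ of order $t$ is the image of $\zeta$ under a homomorphism whose kernel $\fq$ is a maximal ideal of $\Z[\zeta]$ above $p$. If $\alpha$ is a double root, then $\kappa+U$ and $\kappa'+tV$ lie in $\fq$. For $p>n^{1/3}$ we have $p\nmid t\sigma$, and these two conditions prescribe $U$ and $V$ modulo $p$.

For part (a), Lemma~\ref{lem:local} with $m_1=m_2=p$ bounds the probability by
\[
C\big(p^{-2}+p^{-1}N^{-1/2}+N^{-2}\big)\le CT^2\big(p^{-1}n^{-1/3}+n^{-2}\big).
\]

For part (b), let $m_1\to\infty$ in Lemma~\ref{lem:local}. For $p>n^{1/3}$ this gives
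\[
\P(U=u)\le CN^{-1/2},\qquad\P(U=u,\ V\equiv v\bmod p)\le CN^{-1/2}n^{-1/3}.
\]
By the first bound and Hoeffding's inequality, outside an event of probability $O(N^{-1/2})$ we have $\kappa+U\ne0$ and $|U-\E U|\le\sqrt N\log n$. This leaves $O(\sqrt N\log n)$ possible values $u$ of $U$. For each of them, the norm of $\kappa+u$ is a nonzero integer of absolute value at most $(M(n+1))^t$. So $\kappa+u$ lies in at most $Ct$ maximal ideals above primes larger than $n^{1/3}$. Each such ideal prescribes $V$ modulo the prime below it. The probability for the order $t$ is therefore at most
\[
CN^{-1/2}+C\sqrt N\log n\cdot t\cdot N^{-1/2}n^{-1/3}\le Ct\,n^{-1/3}\log n .
\]
Summing over $t\le T$ proves (b).
\end{proof}

\section{Open problems}\label{sec:open}

Two questions are left open.
\begin{enumerate}
\item Is $\disc P$ itself squarefree with positive probability? For $\sigma=1$, the Haar model in the proof of Theorem~\ref{thm:main} suggests the limit
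\[
\frac23\prod_{p>2}\Big(1-\frac{3p-1}{p(p+1)^2}\Big).
\]
By Theorem~\ref{thm:all}, what remains is to exclude large primes $p$ for which $p^2\mid P(a)$ and $p\mid P'(a)$ at some integer $a$. These are three conditions on a base of dimension two. However, they are not the vanishing of three polynomials modulo a prime ideal, so Theorem~\ref{thm:sieve} does not apply.

\item The sum of $1/(p+1)$ over the primes that can divide $\disc P$ is about $\log n$. Does the number of prime factors of $\disc P$ obey a central limit theorem with mean and variance asymptotic to $\log n$? This would seem to require estimates for primes as large as $e^{cn\log n}$ that are much sharper than Theorem~\ref{thm:one}.
\end{enumerate}

\end{document}
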